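\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mP}{\mathbb P}
\newcommand{\mE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\dc}{d_{\rm c}}
\newcommand{\tc}{\theta_{\rm c}}
\newcommand{\vep}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}

\title{Critical points for spread-out self-avoiding walk and percolation
models at and below the upper critical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the critical point $\pc$ of self-avoiding walk, oriented percolation
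and percolation as the range $L$ of the coupling function $D$ tends to
infinity. Above the upper critical dimension $\dc$, van der Hofstad and Sakai
proved that $\pc=1+C(D)+O(L^{-2d})$, where $C(D)$ is a sum over random walk
loops. We show that this formula holds for $d=\dc$ with the same error, and for
$d=\dc-1$ with error $O(L^{-2d}\log L)$. This proves their conjecture in a
stronger form. For $d=\dc-2$ we obtain $\pc=1+cL^{-d}\log L+O(L^{-d})$ with an
explicit $c$, and in lower dimensions we find the order of $\pc-1$. For
range-$L$ percolation in $d=2,3$, we prove the conjecture of Frei and Perkins
that $L^{d-1}(\pc-1)$ converges to the critical value of the measure-valued SIR
epidemic. The leading correction to the mean-field percolation threshold is
thereby identified in every dimension $d\ge2$.
\end{abstract}

\section{Introduction and main results}

When the range $L$ is large, a self-avoiding walk looks locally like a random
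walk, and a percolation cluster like a branching random walk. The critical
point then exceeds its mean-field value 1 only slightly. Van der Hofstad and
Sakai \cite{HS} computed the excess above the upper critical dimension $\dc$,
where the lace expansion converges up to the critical point. They conjectured
that their formula persists for $d=\dc$ and $d=\dc-1$, and that in lower
dimensions the excess is governed by the divergence of their sums.

We confirm these predictions for self-avoiding walk, oriented percolation and
percolation. For percolation in two and three dimensions, random walk loops
give only the order of the excess, and we identify the constant through a
continuum limit.

\subsection{Models}

Let $D$ be a probability distribution on $\{x\in\Z^d:0<\|x\|_\infty\le L\}$
that is invariant under the lattice symmetries. Put $\beta=L^{-d}$ and
$\sigma^2=L^{-2}\sum_xx_1^2D(x)$. As in \cite{HS}, we assume that, uniformly in
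$L$ and $k\in[-\pi,\pi]^d$,
\begin{equation}\label{Dprop}
\|D\|_\infty\le C\beta,\qquad c\,(1\wedge L^2|k|^2)\le1-\hat D(k)\le2-c .
\end{equation}
The main example is
\begin{equation}\label{unif}
D(x)=\frac{\one\{0<\|x\|_\infty\le L\}}{(2L+1)^d-1}.
\end{equation}
Throughout, $L$ is large, and constants do not depend on $L$.

A self-avoiding walk $\omega$ has weight $\prod_ipD(\omega_i-\omega_{i-1})$, and
$\tau_p(x)$ is the total weight of such walks from the origin $o$ to $x$. In
percolation, where we take $d\ge2$, the bonds $\{x,y\}$ are occupied
independently with probabilities $pD(y-x)$. In oriented percolation the same
holds for the bonds $((x,t),(y,t+1))$ of $\Z^d\times\Z$. In these two
\emph{percolation models}, $\tau_p(x)$ is the probability that an occupied path
leads from the origin to the vertex $x$.

In each model the susceptibility $\chi_p=\sum_x\tau_p(x)$ increases continuously
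from 1 to $\infty$ on an interval $[0,\pc)$, on which $\tau_p$ decays
exponentially. For percolation, $\pc$ is also the threshold for an infinite
cluster. See \cite{AN,G,MS}. We add superscripts sa, op and pe when the model
matters.

\subsection{Main results}

Let $\dc=6$ for percolation and $\dc=4$ for the other two models. Define
\begin{gather*}
\Sigma^{\rm sa}(z)=\sum_{n\ge2}z^nD^{*n}(o),\qquad
\Sigma^{\rm op}(z)=\frac12\sum_{n\ge2}z^{2n}D^{*2n}(o),\\
\Sigma^{\rm pe}(z)=z^2D^{*2}(o)+\frac12\sum_{n\ge3}(n+1)z^nD^{*n}(o),
\end{gather*}
and let $a^{\rm sa}=(2\pi\sigma^2)^{-1}$, $a^{\rm op}=(8\pi\sigma^2)^{-1}$ and
$a^{\rm pe}=(8\pi^2\sigma^4)^{-1}$.

\begin{thm}\label{thm:main}
For each of the three models, as $L\to\infty$,
\[
\pc-1=\begin{cases}
\Sigma(1)+O(\beta^2),&d\ge\dc,\\
\Sigma(1)+O(\beta^2\log L),&d=\dc-1,\\
a\,\beta\log\beta^{-1}+O(\beta),&d=\dc-2.
\end{cases}
\]
If $d<\dc-2$, then $\pc-1$ lies between two positive multiples of
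$\beta^{2/(\dc-d)}$.
\end{thm}

Our second theorem involves the measure-valued SIR epidemic in $\R^d$, $d=2,3$.
This is the continuous process $X$ such that, for $\varphi\in C_c^2(\R^d)$,
\begin{equation}\label{MP}
X_t(\varphi)=X_0(\varphi)+\int_0^tX_s\big(\tfrac16\Delta\varphi+\theta\varphi
-\ell_s\varphi\big)\,ds+M_t(\varphi).
\end{equation}
Here $\ell_t$ is the density of $\int_0^tX_s\,ds$, and $M(\varphi)$ is a
continuous martingale with quadratic variation $\int_0^tX_s(\varphi^2)\,ds$. Let
$X_0\ne0$ have a bounded density with compact support. We use the following
results of Lalley, Perkins and Zheng \cite[Theorems 1.2 and 2.2,
Section~1.3]{LPZ}, rescaled from $\frac12\Delta$ to $\frac16\Delta$ as in
\cite{FP}.
\begin{itemize}
\item The solution of \eqref{MP} is unique in law. On $[0,t]$ it has density
$\exp(-\int\ell\,dM-\frac12\int_0^tX_s(\ell_s^2)\,ds)$ with respect to
super-Brownian motion with drift $\theta$.
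\item Almost surely, either $X$ dies out or $X_t(1)\to\infty$.
\item There is a $\tc\in(0,\infty)$, independent of $X_0$, such that $X$ dies
out almost surely if $\theta<\tc$ and survives with positive probability if
$\theta>\tc$.
\end{itemize}

\begin{thm}\label{thm:low}
Let $D$ be given by \eqref{unif} and let $d=2$ or $3$. Then
$L^{d-1}(\pc^{\rm pe}-1)\to\tc$ as $L\to\infty$.
\end{thm}

For \eqref{unif} we have $\sigma^2\to\frac13$ and $\beta^{-1}D^{*n}(o)\to
U^{\star n}(o)$ for $n\ge2$, where $U^{\star n}$ is the $n$-fold convolution of
the uniform density on $[-1,1]^d$. By \eqref{lclt} and dominated convergence,
the two theorems give
\begin{equation}\label{table}
\pc^{\rm pe}-1\sim\begin{cases}
\tc\,L^{1-d},&d=2,3,\\[2pt]
\frac9{2\pi^2}\,L^{-4}\log L,&d=4,\\[2pt]
\big[U^{\star2}(o)+\frac12\sum_{n\ge3}(n+1)U^{\star n}(o)\big]L^{-d},&d\ge5.
\end{cases}
\end{equation}

We turn to earlier work. The case $d>\dc$ of Theorem~\ref{thm:main} is due to
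\cite{HS}, where the cases $d=\dc$ and $d=\dc-1$ were conjectured with error
$o(\beta)$.

For percolation, Penrose \cite{P93} proved that $\pc\to1$. For $d=2,3$, the
order $L^{1-d}$ follows from the lower bound of Frei and Perkins \cite{FP} and
the upper bound of Hong \cite{H1}. Theorem~\ref{thm:low} is Conjecture~1.4 of
\cite{FP}, which goes back to a question in \cite{LPZ}. For $d=4,5,6$, Hong
\cite{H2} proved lower bounds of the orders in \eqref{table}. His constant is
sharp for $d=4$, and is smaller than the one in \eqref{table} for $d=5,6$. He
attributes the conjecture for $d=4$ to Perkins and Zheng. In \cite{H3} he
obtained a super-Brownian scaling limit for $d\ge4$. We know of no earlier upper
bound of the correct order for $d=4,5,6$.

For self-avoiding walk, Penrose \cite{P94} proved a lower bound of order
$\beta\log\beta^{-1}$ when $d=2$. Loop erasure, as in \cite{HSS}, gives
$\pc\le1+\Sigma(1)$ when $d\ge3$. For $d=1$, the scale $L^{-2/3}$ and the link
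with the Edwards model are found in \cite{HHK}, and we claim nothing new there.
Leading-order analogues for weakly self-avoiding walk appear in \cite{BHP}.

The fourth model of \cite{HS} is the contact process, which we do not treat.
For it, the order of $\pc-1$ was found in \cite{BDS}, and the constant for
$d\ge2$ in \cite{DP}. Thus the conjecture of \cite{HS} now holds for all four
models. We leave open the convergence of $L^{2/3}(\pc-1)$ for oriented
percolation and the contact process in $d=1$. We also do not show that the
error terms in Theorem~\ref{thm:main} are optimal.

\subsection{Overview of the proof}

We follow the model only up to the susceptibility at which its bubble or
triangle diagram ceases to be small. We then show that little distance to $\pc$
remains. For $m\in(0,1]$, define $p(m)$ by $\chi_{p(m)}=1/m$, and let
\[
g=g(m)=\beta m^{-\alpha},\qquad\alpha=\tfrac12(\dc-d)\vee\tfrac14 .
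\]
The function $g$ will bound the relevant diagram at $p(m)$.

\begin{prop}\label{prop:flow}
There is an $\vep_0>0$ such that, whenever $g(m)\le\vep_0$,
\[
\pc\ge p(m)+m=1+\Sigma(1-m)+O\Big(\int_m^1g(s)^2\,ds\Big).
\]
\end{prop}

\begin{prop}\label{prop:upper}
There is an $\vep_1\in(0,\vep_0]$ such that, for large $L$, we have
$\pc\le p(m)+Cm$ when $g(m)=\vep_1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m=(\beta/\vep_1)^{1/\alpha}$. Then
\[
\pc=1+\Sigma(1-m)+O\Big(m+\int_m^1g^2\Big).
\]
The error is $O(\beta^2)$, $O(\beta^2\log L)$ and $O(\beta)$ for
$\alpha=\frac14$, $\frac12$ and $1$, respectively. By \eqref{lclt}, the
coefficient of $z^n$ in $\Sigma$ is $O(\beta n^{(\dc-d)/2-2})$, and it has
exactly this order for large even $n$. In particular $\Sigma'(1-s)\le Cg(s)$, so
$\Sigma(1)-\Sigma(1-m)=O(m)$ if $\alpha<1$. If $\alpha=1$, then \eqref{lclt}
gives $\Sigma(1-m)=a\beta\log m^{-1}+O(\beta)$.

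If $\alpha>1$, then for small $m$ the sum $\Sigma(1-m)$ is of order $mg(m)$, and
$\int_m^1g^2\le Cmg(m)^2$. This gives the upper bound. For the lower bound,
apply Proposition~\ref{prop:flow} with $g(m)$ equal to a small enough constant.
\end{proof}

We prove Proposition~\ref{prop:flow} in Section~\ref{s:flow}, by showing that
the differential inequality of Aizenman and Newman \cite{AN} is an equality up
to two-loop errors. The comparison with random walk uses a bootstrap. Similar
bootstraps are standard for the lace expansion, and one is stopped at a finite
susceptibility in \cite{BCHSS}. For $d>\dc$, a different comparison with random
walk based on differential inequalities is developed in \cite{DMPS}.

Section~\ref{s:upper} proves Proposition~\ref{prop:upper} by joining subcritical
walks or clusters with extra bonds. Section~\ref{s:low} proves
Theorem~\ref{thm:low}. Its main step is a version of the Grimmett--Marstrand
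argument \cite{GM} that is uniform in $L$. The appendices contain the random
walk estimates and the scaling limit.

\section{Susceptibility below the critical point}\label{s:flow}

Let $\Gamma=\Z^d$ and $q=D$, except for oriented percolation, where
$\Gamma=\Z^{d+1}$ and $q(x,t)=D(x)\one\{t=1\}$. In Sections~\ref{s:flow} and
\ref{s:upper}, both percolation models have independent \emph{directed} bonds
$(u,v)$, occupied with probability $pq(v-u)$. This does not change $\tau_p$ for
unoriented percolation, since the exploration of a cluster tests each bond in
only one direction. We write $x\to y$ if an occupied path leads from $x$ to $y$.
We use the BK inequality and the tree-graph bounds of \cite{AN}, whose proofs
apply to directed bonds. Exponential decay justifies Russo's formula and the
differentiation of sums for $p<\pc$.

Let $r=2$ for self-avoiding walk and $r=3$ for the percolation models. We drop
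the subscript $p$ and write
\[
\tau(x,y)=\tau(y-x),\quad\check f(x)=f(-x),\quad H=q*\tau,\quad
G_z=\sum_{n\ge0}z^nq^{*n}.
\]
Let $\nu$ be $|\hat q|^2$ times normalised Lebesgue measure on the dual torus.
Let $\|\cdot\|_\nu$ be the norm of $L^r(\nu)$, and put
$T=\beta+\|\hat\tau\|_\nu^r$. Finally, define
\[
E=\tau*H-\partial_p\tau,\qquad\lambda=\frac1{\chi^2}\sum_xE(x),\qquad
\Theta(x)=\begin{cases}\delta_o(x)\,(\tau*H)(x),&r=2,\\
\tau(x)\,(\tau*H)(x),&r=3.\end{cases}
\]
With $m=1/\chi$ and $z=1-m$, we have $dz/dp=1-\lambda$.

\begin{lemma}\label{lem:diag}
Let $p<\pc$ and $p\le2$. There is a $\Theta'\ge0$ such that
$\|\Theta\|_1+\|\Theta'\|_1\le CT$ and
\begin{gather}
0\le E\le\tau*\Theta*\tau,\label{Ebd}\\
\lambda=\|\Theta\|_1-(r-2)\,p\|q\|_2^2+O(T^2),\label{oneloop}\\
0\le\delta_o+pH-\tau\le\Theta'*\tau.\label{first}
\end{gather}
\end{lemma}

Let $\rho(x)=L^{-2}|x|^2$, or $\rho(x,t)=L^{-2}|x|^2+t$ in the oriented case.

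\begin{lemma}\label{lem:rw}
There is an $\vep_0>0$ such that, if $g=g(m)\le\vep_0$ and $p=p(m)$, then
$\lambda\le\frac1{10}$ and
\[
T+|p-z|\le Cg,\quad\|\rho\tau\|_1\le Cm^{-2},\quad
\|\hat\tau-\hat G_z\|_\infty\le Cg/m,\quad
\|\hat\tau-\hat G_z\|_\nu\le Cg^{1+1/r}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Since $dz/dp\le1$ for all $p<\pc$, we have $\pc\ge p(m)+m$.

Write $\|\Theta\|_1=(q*\tau_1*\dots*\tau_r)(o)$ with $\tau_1=\tau_2=\tau$ and
$\tau_3=\check\tau$, and let $q_1=q_2=q$ and $q_3=\check q$. By \eqref{first},
Lemma~\ref{lem:rw} and \eqref{chain} below, replacing $\tau_1$ by
$\delta_o+zq_1*\tau_1$ costs $O(g^2)$. In the term containing $\delta_o$, do the
same with $\tau_2$, and so on. Since $q(o)=0$, we obtain
\[
\|\Theta\|_1=z\sum_{i=1}^r(q*q_i*\tau_i*\dots*\tau_r)(o)+O(g^2).
\]
With $G_z$ in place of $\tau$, this identity is exact. Each term has two factors
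of $q$, so we may apply H\"older's inequality in $L^r(\nu)$. By
Lemma~\ref{lem:rw} and \eqref{Gnorm}, replacing $\tau$ by $G_z$ therefore changes
$\|\Theta\|_1$ by $O(g^2)$. The resulting random walk quantities are
\[
\sum_nnz^{n-1}D^{*n}(o),\qquad\sum_nnz^{2n-1}D^{*2n}(o),\qquad
\sum_n\tbinom{n+1}2z^{n-1}D^{*n}(o)
\]
for sa, op and pe. As $\|q\|_2^2=D^{*2}(o)$, \eqref{oneloop} becomes
$\lambda=\Sigma'(z)+O(g^2)$. Hence $dp/dz=1+\Sigma'(z)+O(g^2)$, and we integrate
from $z=p=0$.
\end{proof}

\subsection{Diagrammatic estimates}

We prove Lemma~\ref{lem:diag}. A \emph{$j$-chain} is a convolution of $j$
factors, each equal to $\tau$ or $\check\tau$. Its convolution with $q$ or
$\check q$ is an \emph{open $j$-chain}. Since $\delta_o\le\tau\le\delta_o+pH$, a
$j$-chain is at most $\delta_o$ plus $p$ times a sum of $j$ open $j$-chains.
Applying this inside an open chain produces a second factor $q$ or $\check q$,
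apart from one term equal to $q$ or $\check q$. Fourier inversion then gives
\begin{equation}\label{chain}
\|f\|_\infty\le CT\quad\text{for every open $j$-chain $f$ with }j\le r.
\end{equation}
In particular $\|\Theta\|_1\le CT$. By Parseval's identity,
\begin{equation}\label{square}
\|\tau*H\|_2^2=\int|\hat\tau|^4\,d\nu\le\chi^{4-r}T.
\end{equation}

Let $r=3$. The same argument with the Hausdorff--Young inequality gives
$\|f\|_3\le CT^{2/3}$ for open 2-chains. Consequently, if $f_1,f_3$ are open
chains and $f_2$ is a chain, with lengths $(3,1,2)$ or $(2,2,2)$, then
\begin{equation}\label{theta}
\sum_yf_1(y)f_2(y)f_3(y)\le CT^2 .
\end{equation}
In the first case, apply \eqref{chain} to $f_1$ and to $\check f_2*f_3$. In the
second, apply \eqref{chain} at $y=o$ and H\"older's inequality elsewhere.

\begin{proof}[Proof of Lemma~\ref{lem:diag} for self-avoiding walk]
Differentiation marks one step of the walk. So $E(x)$ is the weight of
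\emph{intersecting} pairs of self-avoiding walks, from $o$ to $u$ and from $v$ to
$x$, summed against $q(v-u)$. Cutting both walks at a common vertex gives
\eqref{Ebd}, and hence $\lambda\le\|\Theta\|_1$. Similarly, \eqref{first} holds
with $\Theta'=pH(o)\delta_o$.

For the lower bound on $\lambda$, translate $u$ to $o$ and reverse the first
walk. Let $b(x)=\tau(x)^2\one\{x\ne o\}$, so that $\|b\|_1\le CT$. The walks from
$v$ that visit $w$ have total weight between $\chi(\tau-\tau*b)(w-v)$ and
$\chi\tau(w-v)$. The subtracted term bounds the pairs in which the parts before
and after $w$ meet again. Thus the number of common vertices of our two walks
has weighted sum at least $\chi^2(\|\Theta\|_1-2\|b\|_1\|\tau*H\|_\infty)$. The
number of pairs of distinct common vertices has weighted sum at most
$C\chi^2\|b\|_1\|\tau*H\|_\infty$. Bonferroni's inequality now gives
\eqref{oneloop}.
\end{proof}

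\begin{proof}[Proof of Lemma~\ref{lem:diag} for the percolation models]
For $x\ne o$, the event $\{o\to x\}$ is the union over $v$ of the events
$\{(o,v)\text{ occupied},\ v\to x\text{ avoiding }o\}$. The Bonferroni and BK
inequalities give \eqref{first} with $\Theta'=pH(o)\delta_o+p^2H^2$.

Let $\tau^B(v,x)$ be the probability that $v\to x$ avoiding the vertex set $B$,
and let $\cC=\{x:o\to x\}$. The bond $(u,v)$ is vacant and pivotal for $o\to x$
exactly when $u\in\cC$ and $v\to x$ avoiding $\cC$. Therefore
\begin{equation}\label{russo}
\partial_p\tau(x)=\sum_{u,v}\frac{q(v-u)}{1-pq(v-u)}\,
\mE\big[\one\{u\in\cC\}\,\tau^{\cC}(v,x)\big].
\end{equation}
The BK inequality gives $E\ge0$ and
\begin{equation}\label{BK}
\tau^B(v,x)\ge\tau(v,x)-\sum_{w\in B}\tau(v,w)\tau(w,x).
\end{equation}
With the tree-graph bound on $\mP(u,w\in\cC)$, this proves \eqref{Ebd}.

To prove \eqref{oneloop}, we need a converse to \eqref{BK}. Put
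$\chi^B(v)=\sum_x\tau^B(v,x)$ and $\psi(B,v)=1-\chi^B(v)/\chi$. Let
$\Theta''(x)=\tau(x)\sum_{y\ne x}\tau(y)\tau(x,y)$, so that
$\|\Theta''\|_1\le CT$ by \eqref{chain}. We will show below that, for finite $B$,
\begin{equation}\label{conv}
0\le\sum_{w\in B}\tau(v,w)-\psi(B,v)\le\sum_{\substack{w,w'\in B\\w\ne w'}}
\tau(v,w)\tau(w,w')+\sum_{w\in B}(\tau*\Theta'')(w-v).
\end{equation}

Summing \eqref{russo} over $x$ gives
\[
\lambda=-p\|q\|_2^2+\frac1\chi\sum_{u,v}q(v-u)\,
\mE\big[\one\{u\in\cC\}\,\psi(\cC,v)\big]+O(\beta T).
\]
Insert \eqref{conv}. Its last term contributes $O(T^2)$, by the tree-graph bound
and \eqref{chain}. Its double sum contributes
\[
\frac1\chi\sum_u\sum_{w\ne w'}\mP(u,w,w'\in\cC)\,H(w-u)\,\tau(w,w').
\]
Bound the probability by three binary trees. The line from $o$ to the first
branch point cancels the factor $1/\chi$. What remains consists of three chains
joining the second branch point to $w$. The chains through $u$ and through $w'$
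are open, and the lengths are $(3,1,2)$, $(2,2,2)$ or $(2,1,3)$. By
\eqref{theta} and translation invariance,
\begin{equation}\label{half}
\lambda=-p\|q\|_2^2+\frac1\chi\sum_wH(w)\sum_x\mP(x\to o,\ x\to w)+O(T^2).
\end{equation}

Let $\check\cC=\{x:x\to o\}$, and let $\check\psi$ be $\psi$ for the reversed
model. If $x\notin\check\cC$, then every occupied path from $x$ avoids
$\check\cC$. Hence the sum over $x$ in \eqref{half} equals
$\chi\,\mE\,\check\psi(\check\cC,w)$. Apply \eqref{conv} once more. The main term
is $\sum_{w,y}H(w)\tau(y,o)\tau(y,w)=\|\Theta\|_1$, and the term with $\Theta''$
is again $O(T^2)$. The double sum contributes at most
\[
\sum_{w,x}\sum_{y\ne y'}H(w)\,\tau(y,w)\,\tau(y',y)\,\tau(y,x)\,\tau(y',x)\,
\tau(x,o).
\]
This is $O(T^2)$ by the case $(3,1,2)$ of \eqref{theta}, with the chains joining
$y$ to $x$. We have proved \eqref{oneloop}.
\end{proof}

\begin{proof}[Proof of \eqref{conv}]
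The first inequality follows from \eqref{BK}. For the second, order $B$. For
$w\in B$, let $B_w$ be the set of earlier elements, and let $K$ be the set
reached from $v$ avoiding $B_w\cup\{w\}$. Conditioning on the bonds that start in
$K$ gives
\[
\chi^{B_w}(v)-\chi^{B_w\cup\{w\}}(v)
=\mE\big[\one\{v\to w\text{ avoiding }B_w\}\,\chi^{B_w\cup K}(w)\big].
\]
By two applications of \eqref{BK}, this is at least $\chi$ times
\[
\tau(v,w)-\sum_{w'\in B_w}\big[\tau(v,w')\tau(w',w)+\tau(v,w)\tau(w,w')\big]
-\sum_{y\ne w}\mP(v\to w,\ v\to y)\,\tau(w,y).
\]
The last sum is at most $(\tau*\Theta'')(w-v)$. Now sum over $w\in B$.
\end{proof}

\subsection{Comparison with random walk}

\begin{proof}[Proof of Lemma~\ref{lem:rw}]
Let $\Delta=\hat\tau-\hat G_z$, which vanishes at $m=1$. Suppose that
\begin{equation}\label{boot}
p\le2,\qquad\|\Delta\|_\infty\le g^{1/2}/m,\qquad\|\Delta\|_\nu\le g^{1/r}
\end{equation}
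for all $m$ in an interval $[m_0,1]$ with $g(m_0)\le\vep_0$. We prove the bounds
of the lemma on this interval. For small $\vep_0$ they strictly improve
\eqref{boot}, so the lemma follows by continuity. We use repeatedly that
$\int_m^1g(s)^\gamma\,ds/s\le C_\gamma g(m)^\gamma$ for $\gamma>0$.

By \eqref{boot} and \eqref{Gnorm}, $T\le Cg$. Hence $\lambda\le Cg$ and
$|p-z|\le Cg$. By spatial symmetry, $\partial_p\tau\le\tau*H$ implies
$\partial_p\|\rho\tau\|_1\le2\chi\|\rho\tau\|_1+C\chi^2$. Therefore
\[
\partial_z(m^2\|\rho\tau\|_1)\le\frac{Cg}m\,m^2\|\rho\tau\|_1+C,
\]
and Gronwall's lemma gives $\|\rho\tau\|_1\le Cm^{-2}$.

Next we show that $\|\rho\Theta\|_1\le Cg/m$. This is trivial if $r=2$. If $r=3$,
we use $\tau_p(y)\le\int_0^p(\tau_s*H_s)(y)\,ds$ for $y\ne o$, together with
$\rho\,(\tau_s*H_s)\le C((1+\rho)\tau_s)*H_s$. By \eqref{chain},
\[
\|\rho\Theta\|_1\le C\int_0^p\|(1+\rho)\tau_s\|_1\,
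\|\check H_s*\tau_p*H_p\|_\infty\,ds\le CT\int_0^p\chi_s^2\,ds\le Cg/m .
\]

Now let $F=\partial_z\tau-\tau*H=(\lambda\,\tau*H-E)/(1-\lambda)$. This function
is spatially symmetric and $\hat F(0)=0$. By \eqref{Ebd} and the bounds just
proved, $\|F\|_1\le Cgm^{-2}$ and $\|\rho F\|_1\le Cgm^{-3}$. With
$u=|1-\hat q|$, Taylor expansion and \eqref{ubd} give
\begin{equation}\label{F1}
|\hat F|\le Cgm^{-2}\,(1\wedge u/m).
\end{equation}
Also $\|q*F\|_2\le Cg\|\tau*H\|_2$ by \eqref{Ebd}. So \eqref{square} gives
\begin{equation}\label{F2}
\|\hat F\|_\nu^r\le\|\hat F\|_\infty^{r-2}\,\|q*F\|_2^2\le Cg^{r+1}m^{-r}.
\end{equation}

Since $\partial_z\hat G_z=\hat q\hat G_z^2$, we have
\[
\partial_z(\Delta/\hat G_z^2)=\hat q\Delta\cdot(\Delta/\hat G_z^2)
+\hat F/\hat G_z^2 .
\]
By \eqref{boot}, the integral of $|\hat q\Delta|$ in $z$ is bounded. Let $F_s$ be
the value of $F$ at $m=s$. Then \eqref{Gbd} yields
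\[
|\Delta|\le C\int_m^1\Big(\frac{s+u}{m+u}\Big)^2|\hat F_s|\,ds
\le Cg|\hat G_z|+C\int_m^1|\hat F_s|\,ds .
\]
In the last step, the ratio is at most 2 for $s\le u$. By \eqref{F1}, the range
$s>u$ contributes at most $Cgu/(m+u)^2$. The two required bounds on $\Delta$ now
follow from \eqref{F1}, \eqref{F2} and \eqref{Gnorm}.
\end{proof}

\section{Upper bounds on the critical points}\label{s:upper}

In this section we prove Proposition~\ref{prop:upper}. Let $g(m)=\vep\le\vep_0$,
$p=p(m)$ and $\xi=\sigma Lm^{-1/2}$. We choose $\vep$ small and then $L$ large,
so that $m$ is small too.

We first record where the mass of $H$ lies. Let $\pi(x)=(x_1,x_2)/\xi$ for
percolation and $\pi(x,t)=(x_1/\xi,mt)$ for oriented percolation. By
Lemma~\ref{lem:rw}, the characteristic functions of the probability
distributions $mH$ and $mq*G_z$ differ by $O(\vep)$. The latter describes a
random walk at a geometric time. As $\vep,m\to0$, the image of $mH$ under $\pi$
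thus converges to the law of planar, or space-time, Brownian motion at an
exponential time. So there is a $c_0>0$ such that
\begin{equation}\label{spread}
\sum_{x:\,\pi(x)\in V}H(x)\ge c_0\chi
\end{equation}
for every square $V\subset[-2,2]\times[\frac12,2]$ of side $\frac12$. For
self-avoiding walk, the same bound holds for the sum over $\xi\le x_1\le2\xi$.

We also need to confine paths. Let $\phi(a)$ be the total weight of
self-avoiding walks from $o$ that reach spatial distance greater than $a$. For
the percolation models, let it be the expected number of endpoints of such
occupied self-avoiding paths. Thus $\phi(a)=\chi$ for $a<0$.

\begin{lemma}\label{lem:conf}
For all $R>0$, we have $\phi(R\xi)\le C\chi R^{-4}$.
\end{lemma}

\begin{proof}
Let $\mu=\sum_x|x|^4\tau(x)$, where $|x|$ is the spatial norm. Symmetry and
Lemma~\ref{lem:rw} give $\partial_p\mu\le2\chi\mu+CL^4\chi^4$. Since
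$\partial_p\chi\ge\frac9{10}\chi^2$, we get $\mu\le CL^4\chi^3$. Cutting a path
at a marked step or at a pivotal bond gives
\[
\partial_p\phi(a)\le\chi\,\phi(a)+\sum_vH(v)\,\phi(a-|v|).
\]
Put $\Phi=\int_0^\infty a^3\phi(a)\,da$. As $\phi\le\chi$, we have
$\int_0^\infty a^3\phi(a-b)\,da\le\frac32\Phi+Cb^4\chi$. Hence
$\partial_p\Phi\le\frac52\chi\Phi+CL^4\chi^4$. Since
$\frac52\cdot\frac{10}9<3$, it follows that $\Phi\le CL^4\chi^3\le C\xi^4\chi$.
This suffices, because $\phi$ is decreasing.
\end{proof}

\subsection{Self-avoiding walk}

A \emph{piece} is a step from $o$ to some $v$, of weight $q(v)$, followed by a
self-avoiding walk from $v$. We require the walk to stay within distance $R\xi$
of $v$ and to end in $\{\xi\le x_1\le2\xi\}$. Fix $R$ so that the total weight
$w$ of all pieces is at least $c_0\chi/2$.

Concatenate $n$ independent pieces, sampled according to their weights. The
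walks in pieces $i<j$ can meet only if $j-i\le2R+2$, and this event depends only
on the pieces $i,\dots,j$. Given the pieces in between, its probability is at
most $w^{-2}\chi^2\|\tau*H\|_\infty\le C\vep$. For small $\vep$, the Lov\'asz
local lemma shows that all $n$ walks are disjoint with probability at least
$2^{-n}$. Expanding $(p+s)^{|\omega|}$ over the sets of steps that receive the
factor $s$, we obtain
\[
\chi_{p+s}\ge\sum_{n\ge1}s^{n-1}(w/2)^n .
\]
This diverges for $s=4m/c_0$, as required.\qed

\subsection{Percolation models}\label{ss:block}

We will examine the sites of a two-dimensional lattice one at a time, each next
to an earlier success. Suppose that each examination succeeds with conditional
probability at least $1-2\eta$ given the past, where $\eta>0$ is a small absolute
constant. Then the successes dominate the cluster of the origin in supercritical
site percolation, oriented or not, so they are infinite with positive
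probability (cf.\ \cite[Lemma~1]{GM}).

Here the lattice is generated from $o\in\Z^2$ by the steps $(\pm1,1)$. Put
\begin{gather*}
K=4/c_0,\qquad N=\lceil K\chi^2/\eta\rceil,\qquad
H(A,A')=\sum_{x\in A,\,y\in A'}H(y-x),\\
V_b=\pi^{-1}\big(b+[-\tfrac14,\tfrac14]^2\big),\qquad
Q_b=\pi^{-1}\big(b+[-R,R]^2\big).
\end{gather*}
The examined sites $b$ receive disjoint finite sets $A_b\subset Q_b$. Only bonds
that start in their union $W$ have been revealed. Whether or not the sites
succeed, we maintain
\begin{equation}\label{inv}
\|\tau*\one_{A_b}\|_2^2\le\vep^{2/3}\chi N,\qquad
H(A_b,A_{b'})\le\vep^{1/3}N\quad\text{if }\|b-b'\|_\infty\le3R,
\end{equation}
including for $b'=b$. The site $b$ \emph{succeeds} if $|A_b\cap V_b|\ge N$.

To start, note that $|V_o|\ge c\chi^3/\vep$. Indeed, $V_o$ is infinite unless
$\Gamma=\Z^2$, and in that case the bound follows from $g(m)=\vep$. Choose a
uniform $N$-subset from a subset of $V_o$ of this size. The two quantities in
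\eqref{inv} then have means $O(\vep\chi N)$ and $O(\vep N)$. So a successful set
$A_o$ satisfying \eqref{inv} exists.

Let $b$ have a successful parent $a$, and choose $S\subset A_a\cap V_a$ with
$|S|=N$. Add a Poisson number of extra bonds $(u,v)$, with mean $Kmq(v-u)$, for
each $u\in S$ and $v\in\Gamma$. Their endpoints form a Poisson set of intensity
$\zeta=Km\,\one_S*q$. Let $\cC$ be the set reached from these endpoints within
$Q_b\setminus W$. We add the vertices of $\cC$ to $A_b$ in order of discovery,
and reveal the bonds from a vertex only after adding it. We stop if the next
vertex would violate \eqref{inv}. Thus $b$ succeeds if $|\cC\cap V_b|\ge N$ and
$\cC$ satisfies \eqref{inv} in place of $A_b$. We estimate the probabilities of
these events, given the past.

Let $h=\zeta*\tau$. Then $\|h\|_1=KN$, and $\|h\|_2^2\le K^2m\vep^{2/3}N$ by
\eqref{inv}. Moreover $\mP(x\in\cC)\le h(x)$, and the BK inequality gives
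\begin{equation}\label{cov}
\mP(x,y\in\cC)\le\mP(x\in\cC)\,\mP(y\in\cC)+\sum_vh(v)\tau(v,x)\tau(v,y).
\end{equation}
Let $Y_x$ be the sum of $\zeta(v)$ over all $v$ with $v\to x$ within
$Q_b\setminus W$. Then $\mP(x\in\cC)\ge\mE Y_x-\mE Y_x^2$, and the tree-graph
bound gives $\sum_x\mE Y_x^2\le\chi\|h\|_2^2$. Combining \eqref{spread},
Lemma~\ref{lem:conf}, \eqref{BK} and \eqref{inv}, we obtain
\begin{align*}
\mE|\cC\cap V_b|&\ge KN(c_0-CR^{-4})-KH(S,W\cap Q_b)-\chi\|h\|_2^2\\
&\ge KN\big(c_0-CR^{-4}-CR^2\vep^{1/3}-K\vep^{2/3}\big).
\end{align*}
This is at least $2N$ if $R$ is large and then $\vep$ is small. By \eqref{cov},
the variance is at most $KN\chi^2$. Hence $\mP(|\cC\cap V_b|<N)\le\eta$.

Next, \eqref{cov}, \eqref{chain} and \eqref{square} give, for $\vep\chi\ge1$,
\begin{align*}
\mE\|\tau*\one_\cC\|_2^2&\le(KmN)^2\|\tau*H\|_2^2+KN\|\tau*\tau\|_2^2
\le C\vep\chi N,\\
\mE H(\cC,\cC)&\le C\big((KmN)^2+KN\big)T\le C\vep N.
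\end{align*}
For an earlier site $b'$, both $\mE H(\cC,A_{b'})$ and $\mE H(A_{b'},\cC)$ are at
most $\|h\|_2\|\tau*\one_{A_{b'}}\|_2\le K\vep^{2/3}N$. Here we used that
$\|\check\tau*f\|_2=\|\tau*f\|_2$. By Markov's inequality, $\cC$ violates
\eqref{inv} with probability at most $CR^2\vep^{1/3}\le\eta$.

With positive probability, infinitely many vertices are therefore reached from
the finite set $A_o$. Each vertex receives extra bonds at most twice, so
$\pc\le p+2Km$. This completes the proof of Proposition~\ref{prop:upper}.\qed

\section{Critical point for percolation in two and three dimensions}\label{s:low}

We now prove Theorem~\ref{thm:low}. Bonds are again undirected, $D$ is given by
\eqref{unif}, and
\[
m=L^{1-d},\qquad\xi=Lm^{-1/2},\qquad p=1+\theta m .
\]
Constants may depend on $\theta>0$. We rescale the lattice to $\xi^{-1}\Z^d$,
keeping the name $D$ for the step distribution. Bonds then have length $o(1)$,
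and a unit cube contains about $m^{-3}$ vertices. For a function on the lattice
we write $\int f=m^3\sum_xf(x)$. Let $B_R=[-R,R]^d$.

The \emph{mass} of a vertex set $A$ is $m^2|A|$. Its \emph{density}, and its
\emph{capped mass} in a region $U$, are
\[
\ell_A=m^{-1}D*\one_A,\qquad\kappa_U(A)=\int_U(\ell_A\wedge1).
\]
Let $\cG_f$ be a Poisson set of vertices with intensity $m^2f$, and write
$\cG_U$ if $f=\one_U$. These sets are independent of each other and of the bonds.

Let $u=\mP(o\conn\cG_1)$, and let $u_n$ be the probability that an occupied
self-avoiding path of $n$ steps starts at $o$. Splitting according to the first
bond and using Harris' inequality gives $u\le m^2+pu-cu^2$ and
$u_{n+1}\le pu_n-cu_n^2$. Hence, locally uniformly in $\theta$,
\begin{equation}\label{ghost}
u\le Cm,\qquad u_{\lceil1/m\rceil}\le Cm .
\end{equation}
In particular, the cluster of a set $Z$ has mass above $s$ with probability at
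most $Cm|Z|/(1-e^{-s})$.

For $0\le f,f'\le1$, let $A^{t,R}$ be the set of vertices joined to $\cG_f$ by an
occupied self-avoiding path with at most $t/m$ steps and diameter at least $R$.
Counting paths and using Doob's inequality, we get
\begin{equation}\label{trunc}
\mE\,m^2\sum_{x\in A^{t,R}}f'(x)\le C_tR^{-2}\Big(\int f\wedge\int f'\Big).
\end{equation}

The next result is a form of Conjecture~1.2 of \cite{FP}, where an unpublished
proof by Zheng for $d=2$ is reported. The analogue for a village model is due to
Lalley and Zheng \cite{LZ}. We defer the proof to Appendix~\ref{s:limit}.

\begin{prop}\label{prop:limit}
Let $0\le f_L,f_L'\le1$ be supported in a fixed cube and converge weakly to
$f,f'$. Let $I_n$ be the set of vertices at distance $n$ from $\cG_{f_L}$ in the
occupied graph, and let $A_n=I_0\cup\dots\cup I_n$. Then
$X_t^L=m\sum_{x\in I_{\lfloor t/m\rfloor}}\delta_x$ converges in law to the
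solution of \eqref{MP} with $X_0=f\,dx$. For each $t$, the sum of $m^2f_L'$ over
$A_{\lfloor t/m\rfloor}$ converges in law to $\int f'\ell_t$.
\end{prop}

Let $\cV_U$ be the mass of the cluster of $\cG_U$, where $U$ is a finite union of
cubes. By \eqref{ghost}, the mass added after time $t$ is small in probability
when $X_t^L(1)$ is small. Since $X$ either dies out or has $X_t(1)\to\infty$, we
conclude that
\begin{equation}\label{mass}
\cV_U\to\cV_U^\infty:=\int_0^\infty X_t(1)\,dt\quad\text{in law on }[0,\infty].
\end{equation}
The limit is infinite exactly when $X$ survives.

\subsection{The lower bound}

Suppose that $\pc\le1+\theta'm$ for infinitely many $L$, where
$\theta'<\theta<\tc$. Let $Y$ be the mass of the vertices in $B_1$ that belong to
infinite clusters. The mean-field bound $\mP(o\conn\infty)\ge(p-\pc)/p$
\cite{DT} gives $\mE Y\ge c$.

Let $n=\lceil1/m\rceil$ and let $x,y$ be in infinite clusters. Follow an infinite
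path from $y$ until it first meets a given infinite path from $x$, if it ever
does. This shows that one of two things happens. Either $x$ and $y$ start
disjoint $n$-step paths, or they are joined by paths of at most $n$ steps to a
vertex that starts an $n$-step path, all three paths being bond-disjoint. By the
BK inequality and \eqref{ghost},
\[
\mE Y^2\le Cm^4\big(m^{-6}u_n^2+m^{-3}n^2u_n\big)\le C .
\]
So $\mP(\cV_{B_1}=\infty)=\mE[1-e^{-Y}]$ is bounded away from zero. This
contradicts \eqref{mass}, and hence $\liminf_L(\pc-1)/m\ge\tc$.\qed

\subsection{The upper bound}

Fix $\theta>\tc$ and $\vep\in(0,1)$. We state four lemmas, deduce the upper
bound, and prove the lemmas in Section~\ref{ss:lemmas}.

\emph{Sprinkling} means adding a Poisson number of copies of each bond
$\{x,y\}$, with mean $\vep mD(y-x)$. Outside a set $A$, the endpoints of the
sprinkled bonds from $A$ are distributed as $\cG_{\vep\ell_A}$. The sprinkling
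estimate of \cite{GM} would have an exponent of order $\vep m$ here. The first
lemma has an exponent that does not depend on $L$.

\begin{lemma}\label{lem:spr}
Let $A\subset Q$ be finite vertex sets, let $0\le f\le\ell_A\wedge1$, and let $S$
be an independent random vertex set. For all $p\le1+(\theta+1)m$,
\[
\mP\big(S\cap A=\varnothing,\ \cG_{\vep\ell_A}\nconn S\text{ in }Q\setminus A\big)
\le\mP(\cG_f\nconn S\text{ in }Q)^{c\vep}.
\]
\end{lemma}

The second lemma says that a cluster does not concentrate its mass. For smooth
$\psi$ with compactly supported gradient, put
$\Psi=|\nabla\psi|^2+|\nabla^2\psi|$. Dilating $\psi$ by a factor $R$ multiplies
$\int\Psi^2dx$ by $R^{d-4}$, which tends to zero as $R\to\infty$.

\begin{lemma}\label{lem:energy}
For all $\delta,\eta>0$ there is a $c_1>0$ with the following property. Fix a
cube $Q$ and $\psi:\R^d\to[0,1]$ with $\int\Psi^2dx\le c_1$, and put
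$\varphi=\psi^4$. Let $S\subset Q\cap\{\psi=0\}$ be independent of the bonds,
with $m\,\mE|S|$ bounded in $L$. Let $K$ be the cluster of $S$ in $Q$, and let
$Z$ be the set of vertices outside $Q$ joined to $K$ by an occupied bond. Then,
for large $L$, with probability at least $1-\delta$,
\[
m\sum_{x\in Z}\varphi(x)+\int\varphi\ell_K\ge\eta\quad\text{implies}\quad
\int\varphi\,(\ell_K\wedge1)\ge c_1 .
\]
\end{lemma}

An \emph{$R$-face} is an image of $[R/2,R]\times[0,R]^{d-1}$ under a symmetry of
the cube $B_R$. Only the next lemma uses $\theta>\tc$.

\begin{lemma}\label{lem:face}
For every $\delta>0$ there is an $R_0$ such that the following holds for every
$k$, for all large $R$, and then for all large $L$. If $K$ is the cluster of
$\cG_{B_{R_0}}$ in $B_R$ and $F$ is an $R$-face, then
$\mP(\kappa_F(K)\ge k)\ge1-\delta$.
\end{lemma}

\begin{lemma}\label{lem:local}
For all $R_1,\eta>0$ there are $c_2>0$ and $R_2\ge R_1$ such that
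\[
\mP(\cG_f\conn\cG_{f'}\text{ in }B_{R_2})\ge c_2\int f'-o(1)
\]
as $L\to\infty$, uniformly over $0\le f,f'\le\one_{B_{R_1}}$ with $\int f\ge\eta$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:low}]
Let $\delta$ be small, and take $R_0$ from Lemma~\ref{lem:face}. Take $c_1$ from
Lemma~\ref{lem:energy} with $\eta=1$. Fix a $\psi$ allowed in that lemma which
equals 1 on $B_{R_0+1}$ and is supported in some $B_{R_1}$. Take $c_2$ and $R_2$
from Lemma~\ref{lem:local} with $\eta=c_1$. Then choose $k$, $R$ and $L$ large,
in this order.

\emph{Geometry.} For $b\in\Z^2\times\{0\}^{d-2}$, let $Q_b=Rb+B_{4R}$ and
\[
U_{b,j}=\Big\{x:\sum_{i=1}^d\big(|x_i/R-b_i|-1\big)_+\le j/3\Big\}.
\]
If $a$ and $b$ are neighbours, then $U_{a,2}\subset U_{b,5}$. Let $j\in\{3,4,5\}$,
and write $U=U_{b,j}$, $U'=U_{b,j-1}$ and $Q=Q_b$. Every $x\in U$ has
$x+B_R\subset Q$, and $x+F_x\subset U'$ for some $R$-face $F_x$. To see this, let
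$F_x$ point towards $Rb$ in every coordinate, with the factor $[R/2,R]$ in the
coordinate of the largest summand. No summand increases. The largest one either
vanishes or decreases by at least $\frac12$, which suffices since $d\le3$.

\emph{A target that detects capped mass.} Place Poisson centres on the vertices
of $U'$ with intensity $m^3/k$. Around each centre $y$, place a Poisson set with
intensity $m^{-1}D(\cdot-y)$. The union $S$ of the latter sets satisfies, for
every $A$,
\begin{equation}\label{target}
e^{-\kappa_{U'}(A)/k}\le\mP(S\cap A=\varnothing)
=\exp\Big(-\frac1k\int_{U'}(1-e^{-\ell_A})\Big)\le e^{-\kappa_{U'}(A)/2k}.
\end{equation}

\emph{Gluing.} This step is in the spirit of the target lemma of \cite{KN}. We
claim that, if $0\le f\le\one_U$ and $\int f\ge k$, then
\begin{equation}\label{glue}
\mP_{p+\vep m}(\cG_f\nconn S\text{ in }Q)\le14\delta+\delta^{c\vep}.
\end{equation}
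Let $K$ be the cluster of $S$ in $Q$ at parameter $p$. For a vertex $x\in U$, let
$S_x$ be the part of $S\cap(x+B_R)$ that comes from centres in $x+F_x$. Let
$K_x\subset K$ be its cluster in $x+B_R$. Apply Lemma~\ref{lem:face} with
$2k\log\delta^{-1}$ in place of $k$, and \eqref{target} with $x+F_x$ in place of
$U'$. They show that $K_x$ meets $\cG_{x+B_{R_0}}$ with probability at least
$1-2\delta$. So $K_x$ has mass at least 1 in $x+B_{R_0}$ with probability at
least $1-6\delta$. By Lemma~\ref{lem:energy}, with probability at least
$1-7\delta$,
\begin{equation}\label{near}
\kappa_{x+B_{R_1}}(K)\ge c_1 .
\end{equation}

By pigeonholing over unit cubes, we can choose vertices $x_i\in U$ such that the
cubes $x_i+B_{R_2}$ are disjoint and
$\sum_i\int_{x_i+B_{R_1}}f\ge ckR_2^{-d}$. Their number is bounded in $L$. By
Markov's inequality, with probability at least $1-14\delta$, those $x_i$ that
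satisfy \eqref{near} carry half of this sum. Fix such a $K$. In an independent
configuration, Lemma~\ref{lem:local} applied in the disjoint cubes gives
\[
\mP(\cG_{\ell_K\wedge1}\nconn\cG_f\text{ in }Q)\le
\exp(-cc_2kR_2^{-d})+o(1)\le\delta,
\]
by the choice of $k$. Given $K$, the bonds within $Q\setminus K$ are
unconditioned. By Lemma~\ref{lem:spr} with $A=K$ and target $\cG_f$, sprinkling
joins $K$ to $\cG_f$ with probability at least $1-\delta^{c\vep}$. This proves
\eqref{glue}.

\emph{Exploration.} We now work at parameter $p+\vep m$. We grow a finite set
$A$, and reveal only bonds with an endpoint in $A$. Initially $A$ consists of all
vertices of $B_{2R}$, so that $\kappa_{U_{o,2}}(A)\ge k$.

Suppose that $\kappa_U(A)\ge k$. A \emph{move} from $U$ to $U'$ makes a new
sprinkling in $Q$. It then adds to $A$ the cluster in $Q\setminus A$ of the
endpoints of the sprinkled bonds from $A\cap Q$. Let $A'$ be the result. Apply
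Lemma~\ref{lem:spr} to $A\cap Q$ and $f=\one_U(\ell_A\wedge1)$, with $S$
independent of the exploration. By \eqref{target} and \eqref{glue}, given the
past,
\[
\mP(\kappa_{U'}(A')<k)\le e\,\mP(S\cap A'=\varnothing)
\le e\,(14\delta+\delta^{c\vep})^{c\vep}.
\]

Call $b$ successful if $\kappa_{U_{b,2}}(A)\ge k$ after its examination. We
examine a neighbour $b$ of a successful site by the three moves
$U_{b,5}\to U_{b,4}\to U_{b,3}\to U_{b,2}$. For small $\delta$, the comparison
stated in Section~\ref{ss:block} shows that $A$ becomes infinite with positive
probability. A bond lies in at most 81 cubes $Q_b$, so it is sprinkled at most
243 times. Therefore $\pc\le1+(\theta+244\vep)m$ for large $L$. Letting
$\vep\downarrow0$ and $\theta\downarrow\tc$ completes the proof.
\end{proof}

\subsection{Proofs of the lemmas}\label{ss:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:spr}]
Let $K$ be the cluster of $S$ in $Q\setminus A$, and let
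$Y=m^2\sum_{x\in K}\ell_A(x)$. The left-hand side equals
$\mE[e^{-\vep Y};S\cap A=\varnothing]$.

Condition on $S$ and $K$, with $S\cap A=\varnothing$. The set $Z$ of vertices of
$A$ joined to $K$ by an occupied bond has mean size at most $pY/m$. We have
$\cG_f\nconn S$ in $Q$ if $\cG_f$ misses $K$ and no vertex of $Z$ is connected to
$\cG_f$ in $Q\setminus K$. By \eqref{ghost} and the inequalities of Harris and
Jensen, this has probability at least
$e^{-Y}\mE(1-Cm)^{|Z|}\ge e^{-C'Y}$, where $C'\ge1$. Hence
\[
\mP(\cG_f\nconn S\text{ in }Q)\ge\mE[e^{-C'Y};S\cap A=\varnothing],
\]
and H\"older's inequality gives the claim with $c=1/C'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
As in \cite{BDS,FP}, we use the fact that a dense cluster suppresses many of its
own births. Explore $K$ one vertex at a time, revealing the bonds from that
vertex to all undiscovered vertices. Let $M$ be the compensated sum of
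$m\varphi(y)$ over the newly discovered vertices $y$, and put
$a=\int\varphi\ell_K$. The predictable variation of $M$ is at most $2a$. Of any
two vertices of $K$, one is already discovered when the other is explored. Hence,
for any $0\le\varphi\le1$,
\begin{equation}\label{balance}
m\sum_Z\varphi+\frac m2\sum_{x,y\in K}D(x-y)\big(\varphi(x)\wedge\varphi(y)\big)
\le m\sum_S\varphi+M+\theta a+m\sum_K(D*\varphi-\varphi).
\end{equation}

Partition the lattice into cubes of $L^d$ vertices, and let $n_i$ be the number
of vertices of $K$ in the $i$th cube. Then $\int\ell_K^2$ is comparable to
$m\beta\sum_in_i^2$, and $D\ge c\beta$ between distinct vertices of one cube.
Note that $\beta/m\to0$. First take $\varphi=1$ in \eqref{balance}. We get
$\mE\int\ell_K^2\le C+C\,\mE\int\ell_K$. By the Schwarz inequality, both means
are bounded in $L$.

Now take $\varphi=\psi^4$, which varies by $o(1)$ over the length of a bond. The
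double sum in \eqref{balance}, with its prefactor, is at least
$2c\int\varphi\ell_K^2-o_\mP(1)$. Since $|\nabla^2\varphi|\le C\psi^2\Psi$, the
last term is at most
\[
C\int\psi^2\Psi\ell_K+o_\mP(1)\le c\int\varphi\ell_K^2+Cc_1+o_\mP(1).
\]
The Dubins--Savage inequality \cite{DS} states that
$\mP(M\ge s+\gamma\langle M\rangle)\le(1+\gamma s)^{-1}$ for $s,\gamma>0$. Take
$s=\eta/4$, $\gamma$ large and $c_1$ small. For large $L$, with probability at
least $1-\delta$,
\[
m\sum_Z\varphi+a+c\int\varphi\ell_K^2\le\eta/2+C_1a,
\]
where $C_1$ does not depend on $Q$, $\psi$ or $S$. Under the premise of the
lemma, we get $a\ge\eta/2C_1$ and $c\int\varphi\ell_K^2\le C_1a$. The Schwarz
inequality gives
\[
a^2\le\int\varphi\,(\ell_K\wedge1)\int\varphi\,(\ell_K+\ell_K^2),
\]
and the conclusion follows after decreasing $c_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:face}]
Let $w(U)=\mP(\cV_U^\infty<\infty)$. This is less than 1, and it is decreasing in
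$U$ by \eqref{mass}. We first show that $w_*=\inf_Rw(B_R)$ vanishes. Let $B$ be a
cube, $B'$ a translate and $\gamma>0$. Choose $t$ with
$\mP(t\le\cV_B^\infty<\infty)\le\gamma$. For $t'>t$,
\[
\mP(\cV_{B\cup B'}<t')\le\mP(\cV_B\le t,\ \cV_{B'}\le t)+2\mP(t\le\cV_B\le t').
\]
By Proposition~\ref{prop:limit} and \eqref{trunc}, the cluster of $\cG_B$ within a
large enough cube has mass at most $t$ with probability at most
$w(B)+\gamma+o(1)$. If $B'$ is far away, the corresponding restricted clusters
for $B$ and $B'$ are independent. Letting $L\to\infty$ and then $t'\to\infty$
gives $w_*\le(w(B)+\gamma)^2+2\gamma$. Thus $w_*\le w_*^2$, and $w_*=0$.

Fix $R_0$ with $w(B_{R_0})<\delta$. For $s>R_0$, let $K_s$ be the cluster of
$\cG_{B_{R_0}}$ in $B_s$, and let $Z_s$ be the corresponding set $Z$ of
Lemma~\ref{lem:energy}. By \eqref{ghost}, the mean mass of $K_s$ is at most
$Cs^d$, and for every $t$,
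\[
\mP(m|Z_s|<\eta)\le\mP(\cV_{B_{R_0}}\le t+1)+Cs^d/t+C\eta .
\]
So there is an $\eta$, independent of $s$, such that $\mP(m|Z_s|<\eta)\le2\delta$
for large $L$. Take $c_1$ from Lemma~\ref{lem:energy} for these $\delta$ and
$\eta$.

Fix $J$ and put $s_j=\frac R2+\frac{jR}{2J+2}$. For $1\le j\le J$, let $\psi_j$
vanish on $B_{(s_{j-1}+s_j)/2}$ and equal 1 outside $B_{s_j}$. We can take
$\psi_j$ to be the dilation by $R$ of a fixed function. For large $R$,
Lemma~\ref{lem:energy} then shows that $\int\psi_j^4(\ell_{K_{s_j}}\wedge1)\ge
c_1$ with probability at least $1-3\delta$. These integrands have disjoint
supports in $B_R\setminus B_{R/2}$. By Markov's inequality, $K_R$ has capped mass
at least $Jc_1/2$ in this shell with probability at least $1-6\delta$.

The shell is covered by the $n=d2^d$ faces. Take $J\ge2nk/c_1$. By symmetry and
Harris' inequality, $\mP(\kappa_F(K_R)<k)\le(6\delta)^{1/n}$ for each face $F$.
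This suffices, since $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Consider super-Brownian motion with drift $\theta$, started from $f\,dx$. For
$x\in B_{R_1}$, its occupation density satisfies $\mE\ell_1(x)\ge c$ and
$\mE\ell_1(x)^2\le C$, uniformly in $f$ and $x$. So $\mP(\ell_1(x)\ge c)\ge c$.
The martingale in the density of the epidemic has quadratic variation at most
$\int\ell_1^3$. This is tight uniformly in $f$, by comparison with
$f=\one_{B_{R_1}}$. The density is therefore bounded below outside an event of
arbitrarily small probability.

It follows that $\mE[\ell_1(x)\wedge1]\ge c$ for the epidemic as well. Hence
$\mE[1-e^{-\int f'\ell_1}]\ge2c_2\int f'$ for some $c_2>0$. Any sequence of pairs
$(f_L,f_L')$ has a weakly convergent subsequence, to which
Proposition~\ref{prop:limit} applies. By \eqref{trunc}, discarding the paths that
leave $B_{R_2}$ costs at most $c_2\int f_L'$ if $R_2$ is large.
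\end{proof}

\appendix
\section{Random walk estimates}

We use the notation of Section~\ref{s:flow}, with $u=|1-\hat q|$ and $z=1-m$. By
\eqref{Dprop},
\begin{equation}\label{ubd}
u\ge c\,\big(1\wedge(L^2|k|^2+|\omega|)\big),
\end{equation}
where $\omega\in[-\pi,\pi]$ is dual to time in the oriented case and is absent
otherwise. In the oriented case, combine $u\ge1-|\hat D(k)|\ge c(1-\hat D(k))$
with $u\ge|1-e^{i\omega}|-(1-\hat D(k))$. Since $|1-z\hat q|\ge m\vee(u-m)$, we
also have
\begin{equation}\label{Gbd}
(m+u)^{-1}\le|\hat G_z|\le3(m+u)^{-1}.
\end{equation}
Let $d'=d+2$ for oriented percolation and $d'=d$ otherwise. The measure $\nu$ has
total mass $O(\beta)$, so \eqref{ubd} gives $\nu(u\le s)\le C\beta s^{d'/2}$. As
$r-d'/2=(\dc-d)/2$, a dyadic decomposition yields
\begin{equation}\label{Gnorm}
\|\hat G_z\|_\nu^r\le Cg(m).
\end{equation}

Finally, uniformly in $L$ and $n\ge2$,
\begin{equation}\label{lclt}
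D^{*n}(o)=\beta\,(2\pi\sigma^2n)^{-d/2}\big(1+O(n^{-1})\big).
\end{equation}
Indeed, $c\le\sigma^2\le1$, and for small $L|k|$ we have
$\hat D(k)=\exp(-\frac12\sigma^2L^2|k|^2+O(L^4|k|^4))$. Integrating $\hat D^n$
over this region gives the right-hand side. Elsewhere $|\hat D|\le1-c$, and the
contribution is at most $(1-c)^{n-2}\|D\|_2^2\le C\beta(1-c)^n$.

\section{Scaling limit for the spread-out uniform model}\label{s:limit}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Given the past, the vertices $y$ belong to $I_{n+1}$ independently, with
probabilities
\[
\pi_n(y)=\one\{y\notin A_n\}\Big[1-\prod_{x\in I_n}\big(1-pD(y-x)\big)\Big].
\]
The function $k_n=pD*\one_{I_n}-\pi_n$ is nonnegative, and it equals
$p\one_{A_n}(D*\one_{I_n})+O((D*\one_{I_n})^2)$. Let $N=\lfloor t/m\rfloor$,
$A=A_{N-1}$, $\mu_t=m^2\sum_{x\in A}\delta_x$ and
$K_t(\varphi)=m\sum_{n<N}\sum_yk_n(y)\varphi(y)$. For bounded $\varphi$,
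\begin{equation}\label{dMP}
X_t^L(\varphi)=X_0^L(\varphi)+\mu_t\big(m^{-1}(pD*\varphi-\varphi)\big)
-K_t(\varphi)+M_t^L(\varphi),
\end{equation}
where $M^L(\varphi)$ is a martingale with predictable variation
$m^2\sum_{n<N}\sum_y|\varphi|^2\pi_n(1-\pi_n)$. Clearly $X_0^L\to f\,dx$.

Couple $X^L$ below the branching random walk $Y^L$ in which no birth is
suppressed \cite[Section~2.2]{FP}. Then $X_t^L(1)$, $\mu_t(1)$ and
$M_t^L(\varphi)$ have bounded second moments, uniformly for $|\varphi|\le1$. By
\eqref{dMP}, so does $K_t(1)$. Decomposing pairs of particles according to their
last common ancestor and using \eqref{lclt}, we get, for $n\le N$,
\[
\mE\sum_{x,y\in I_n}(D+D^{*2})(x-y)\le Cm^{-1}(m^2+\beta\log L)\to0 .
\]
So pairs in the same generation are negligible. For bounded, uniformly continuous
$\varphi$, it follows that
$\langle M^L(\varphi)\rangle_t=\mu_t(|\varphi|^2)+o_\mP(1)$ and, by symmetry,
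\begin{equation}\label{kill}
K_t(\varphi)=\frac m2\sum_{x,y\in A}\varphi(x)D(x-y)+o_\mP(1).
\end{equation}

Next we control the high frequencies of $\mu_t$. Taking $\varphi=e^{ik\cdot x}$
in \eqref{dMP} and using \eqref{Dprop} gives
\[
\mE|\hat\mu_t(k)|^2\le C\big((1+|k|)^{-4}+m^2\big),\qquad k\in\xi[-\pi,\pi]^d.
\]
The first term is integrable, since $d<4$. For the second, the $L^1$ bound on the
Dirichlet kernel gives $m^2\int|\hat D(k/\xi)|\,dk\le Cm^{-1}\beta\log^dL\to0$,
where $\hat D$ is the transform on $\Z^d$. Hence
\begin{equation}\label{UV}
\lim_{R\to\infty}\limsup_{L\to\infty}\mE\int_{|k|>R}|\hat D(k/\xi)|\,
|\hat\mu_t(k)|^2\,dk=0 .
\end{equation}

By the standard superprocess limit argument \cite[Chapter~II]{Pe}, $Y^L$
converges to super-Brownian motion $Y$ with drift $\theta$. Its occupation
density $\ell^Y$ is jointly continuous \cite{Su}, and has compact support on
bounded time intervals. By domination, the processes $(\mu_t)$ are tight. Pass to
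a subsequence along which they converge jointly with $Y^L$.

The Fourier transform of $\ell_A$ is $\hat D(k/\xi)\hat\mu_t(k)$. By \eqref{UV},
the limit of $\mu_t$ thus has a density $\ell_t$, and $\ell_A\to\ell_t$ in law in
$L^2$. For $\varphi=e^{ik'\cdot x}$, the main term in \eqref{kill} equals
\[
\frac1{2(2\pi)^d}\int\hat D(k/\xi)\,\hat\mu_t(k+k')\,\overline{\hat\mu_t(k)}\,dk .
\]
By \eqref{UV} again, $K_t(\varphi)\to\frac12\int\varphi\ell_t^2$ jointly in law.
This extends to Schwartz functions $\varphi$ by superposition.

For $s<t$ we have $0\le\ell_t-\ell_s\le\ell_t^Y-\ell_s^Y$ almost everywhere.
Define $\ell_t(x)$ as the upper limit of averages over small cubes, as in
\cite{LPZ}. Then $t\mapsto\ell_t(x)$ is continuous for almost every $x$, and the
chain rule gives
\[
\frac12\int\varphi\ell_t^2=\int_0^tX_s(\ell_s\varphi)\,ds
\]
for any limit $X$ of $X^L$.

Such limits exist. The increasing processes $K_t(1)$ have a continuous limit, and
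they dominate the increments of $K_t(\varphi)$ for $|\varphi|\le1$. The fourth
powers of the jumps of $M^L(\varphi)$ have total mean $O(m)$. For smooth
$\varphi$ with bounded derivatives, $m^{-1}(pD*\varphi-\varphi)$ converges
uniformly to $\frac16\Delta\varphi+\theta\varphi$. So every term in \eqref{dMP}
is tight with continuous limits, and $Y^L$ supplies compact containment. Thus
$X^L$ is tight, and each limit solves \eqref{MP}. Uniqueness gives the first
assertion.

Finally, take $\varphi=f_L'$ in \eqref{dMP} and multiply by $m$. This gives
$\mu_t(f_L')=\int f_L'\ell_A+o_\mP(1)$. The second assertion follows, because
$\ell_A$ converges in $L^2$ and $f_L'$ converges weakly.
\end{proof}

\end{document}
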